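\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\tp}{{\mathsf T}}
\newcommand{\lang}{\longrightarrow}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
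\numberwithin{equation}{section}

\title{\bf\boldmath On the Galois cohomology of quadratic twists\\ of $2$-adic representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $V$ be an irreducible, finitely ramified $2$-adic representation of the absolute Galois group of $\Q$ and let $V_d$ be its twist by $\Q(\sqrt d)$. For all squarefree $d$ outside a set of density zero, we prove that the Selmer group of $V_d$ has the least dimension allowed by global duality, up to the dimension of the space of invariant alternating forms on $V$. Nothing is assumed about the image of the representation, its reduction modulo $2$ or the local conditions. It follows that Jannsen's vanishing conjecture for $H^i(\bar Y,\Q_2(r))$, where $r>i+1$ or $r\leq0$, holds for almost all quadratic twists, for every smooth projective variety $Y$ over a number field. Furthermore, for every abelian variety $A$ over $\Q$, almost all quadratic twists have $2^\infty$-Selmer corank at most the Picard number of $A$ over $\Q$.
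\end{abstract}

\section{Introduction}

Let $V$ be a continuous representation of $G_\Q$ on a $\Q_2$-vector space of dimension $n$, unramified outside a finite set of places $\Sigma\supset\{2,\infty\}$. For a squarefree integer $d$, let $\chi_d$ be the character of $\Q(\sqrt d)$ and $V_d=V\otimes\chi_d$. We write $\Sigma_d$ for the union of $\Sigma$ with the set of prime divisors of $d$. Suppose that we are given subspaces $\cL_v\subset H^1(\Q_v,V_d)$, $v\in\Sigma$, which depend only on the class of $d$ in $\Q_v^\times/\Q_v^{\times2}$. We put
\[
\Sel(V_d)=\ker\Big(H^1(G_{\Sigma_d},V_d)\lang\prod_{v\in\Sigma}H^1(\Q_v,V_d)/\cL_v\Big)
\]
and
\[
e_d=\sum_{v\in\Sigma}\big(\dim\cL_v-\dim H^0(\Q_v,V_d)\big).
\]
If $\Sigma_d\neq\Sigma$, global duality gives $\dim\Sel(V_d)\geq\max(0,e_d)$. Upper bounds are much harder to obtain. Jannsen's conjecture \cite{Ja}, which includes those of Leopoldt and Schneider, and the Bloch--Kato conjecture \cite{BK} in weight $\neq-1$ predict equality for suitable $V$ and $\cL_v$. For elliptic curves, Goldfeld's conjecture \cite{Go} predicts rank at most one for almost all twists. Here and below, \emph{almost all} means all squarefree $d$ with $|d|\leq X$, apart from $o(X)$ exceptions.

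A.~Smith \cite{Sm1,Sm2} determined the distribution of the Selmer groups in many families of twists, under hypotheses on the reduction of $V$ and on the local conditions. In \cite{Sm3} he removed these hypotheses for elliptic curves over $\Q$. Two phenomena stand in the way of a general result. If the reduction of $V$ is reducible, the Selmer groups of finite level can be unbounded on average, see \cite{KS}. Moreover, $V$ can be congruent to $V^*=\Hom(V,\Q_2(1))$ without being isomorphic to it. This already happens for every Tate twist of the Tate module of an abelian variety.

In this paper we obtain the expected upper bound without any such hypothesis. Let $\alpha(V)$ be the dimension of the space of alternating $G_\Q$-equivariant pairings $V\times V\to\Q_2(1)$.

\begin{theorem}\label{main}
Let $V$ be irreducible and let the local conditions $\cL_v$ be arbitrary. Then, for almost all $d$,
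\[
\dim\Sel(V_d)\leq\max\big(0,\,e_d+\alpha(V)\big).
\]
\end{theorem}

\begin{theorem}\label{appl}
Each of the following assertions holds for almost all $d$.
\begin{itemize}
\item[\rm(i)] If $V$ is semisimple, then $H^2(G_{\Sigma_d},V_d)\to\bigoplus_{v\in\Sigma}H^2(\Q_v,V_d)$ is an isomorphism.
\item[\rm(ii)] Let $Y$ be a smooth projective variety over a number field $K$ and let $r>i+1$ or $r\leq0$. Let $\Sigma$ contain the primes which ramify in $K$ or lie below a place of bad reduction. Then
\[
H^2\big(G_{K,\Sigma_d},\,H^i_{\mathit{et}}(\bar Y,\Q_2(r))\otimes\chi_d\big)=0.
\]
\item[\rm(iii)] If $V$ is irreducible, de Rham at $2$ and $\alpha(V)=0$, then
\[
\dim H^1_f(\Q,V_d)=\max\big(0,\ \dim D_{\mathrm{dR}}(V)/\mathrm{Fil}^0-\dim H^0(\R,V_d)\big).
\]
\item[\rm(iv)] If $A$ is an abelian variety over $\Q$ with quadratic twists $A_d$, then
\[
\mathrm{rank}\,A_d(\Q)\leq\mathrm{corank}\,\Sel_{2^\infty}(A_d)\leq\mathrm{rank}\,\mathrm{NS}(\bar A)^{G_\Q}.
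\]
In particular, the rank is at most one if\/ $\mathrm{End}_\Q(A)=\Z$.
\end{itemize}
\end{theorem}

\begin{remarks}
1. Assertion (ii) is Jannsen's conjecture for the twist. He also conjectures the vanishing in the range $0<2r<i+1$. There (i) reduces it, for almost all twists of a semisimple $H^i$, to the corresponding local statement.

\noindent
2. We have $\alpha(V)=0$ whenever $V$ is pure of weight $\neq-1$. For the realization of a motive of such a weight, (iii) is the dimension predicted by Bloch and Kato.

\noindent
3. We treat only the prime $2$ and twists by rational integers. We obtain no statement about an individual twist, and in (iv) we do not determine the proportions of the possible ranks.
\end{remarks}

For elliptic curves, (iv) is due to Smith \cite{Sm3}. In higher dimension, \cite{Sm1,Sm2} give the distribution under the hypotheses mentioned above, and a bounded average rank in general. The case $i=0$, $r\geq2$ of (ii) holds for all $d$ by a theorem of Soul\'e \cite{So}. To our knowledge, none of the four assertions was known in the generality stated here.

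Several ideas in the proof come from earlier work. The comparison of the twists at the vertices of a cube, through a Frobenius element in a governing field, is Smith's, and so is the passage between different lattices in $V$. That a first moment at high level bounds the rank was observed in \cite{BS} and used over function fields in \cite{EL}. The presentation in section~\ref{rel-sec} follows Koch \cite{Ko}, and the pairing in section~\ref{coord-sec} is a variant of the Cassels--Tate pairing, cf.\ \cite{Fl,MS}. The congruence between $\Z_2$ and $\Z_2(1)$ was dealt with by Koymans and Pagano \cite{KP} in their work on the negative Pell equation. Our main new tool is a form of the reciprocity law with values in tensors (Lemma~\ref{tensor}). It gives the variation of the pairing in a cube in the presence of congruences of any depth (Proposition~\ref{cube}).

\section{Generators and relations}\label{rel-sec}

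We fix a finite Galois extension $L_0|\Q$, unramified outside $\Sigma$, such that $G_{L_0}$ acts on $V$ through a pro-$2$-group. For $v\in\Sigma$ we fix a decomposition group $G_v\subset G_\Q$; it is finitely generated (\cite{NSW}, 7.4.1). We also fix a finite family $\Gamma$ of elements of $G_\Q$ which contains disjoint subfamilies $\Gamma_v$ generating $G_v$, $v\in\Sigma$, and which generates the Galois group over $\Q$ of the maximal $2$-extension of $L_0$ unramified outside $\Sigma$. The cyclotomic character is denoted by $\kappa$, and we identify $\Z_2(1)$ with $\Z_2$ as a group.

Now let $S$ be a finite set of primes disjoint from $\Sigma$. Let $\cG$ be the Galois group over $\Q$ of the maximal $2$-extension of $L_0$ unramified outside $\Sigma\cup S$, and $\cG_0$ the subgroup fixing $L_0$. For $q\in S$ we choose a decomposition group $G_q$, a Frobenius lift $\Fr_q\in G_q$ and a lift $\tau_q\in G_q$ of a generator of tame inertia. By the Frattini argument, $\Gamma$ and the $\tau_q$ generate $\cG$.

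We take the free profinite group on the symbols $\gamma\in\Gamma$ and $\tau_q$, $q\in S$, and replace the kernel of its map to $\Gal(L_0|\Q)$ by the maximal pro-$2$ quotient $\cF_0$ of that kernel. This gives a group $\cF$ and an exact sequence
\[
1\lang\cR\lang\cF\lang\cG\lang1,\qquad\cR\subset\cF_0.
\]
Put $\mu=\Q_2/\Z_2(1)$. For $v\in\Sigma$, let $\cR_v$ be the kernel of the map from the free profinite group on $\Gamma_v$ to $G_v$. By Pontryagin duality, there is an $r_v\in\cR_v$ with
\begin{equation}\label{rv}
\inv_v(\mathrm{tg}\,f)=f(r_v)\quad\text{for all }f\in\Hom_{G_v}(\cR_v,\mu),
\end{equation}
where $\mathrm{tg}$ is the transgression. We also write $r_v$ for its image in $\cR$. Given a lift $\sigma_q\in\cF$ of $\Fr_q$, we put $r_q=\sigma_q\tau_q\sigma_q^{-1}\tau_q^{-q}\in\cR$.

\begin{proposition}\label{pres}
The lifts $\sigma_q$ can be chosen such that the following hold.
\begin{itemize}
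\item[\rm(i)] There are $u_q\in\Z_2^\times$ and $s_\gamma\in\cR$ such that, in $\cR^{ab}$,
\[
\sum_{v\in\Sigma}[r_v]+\sum_{q\in S}u_q[r_q]+\sum_{\gamma\in\Gamma}(\gamma-\kappa(\gamma))[s_\gamma]=0.
\]
\item[\rm(ii)] As a closed normal subgroup, $\cR$ is generated by the $r_q$, $q\in S$, and a set $R_0$ whose cardinality is bounded in terms of $L_0$, $\Sigma$ and $\Gamma$.
\end{itemize}
\end{proposition}

\begin{proof}
Start with arbitrary lifts and let $f\in\Hom_\cG(\cR,\mu)$. For $q\in S$, the restriction of $\mathrm{tg}\,f$ to $G_q$ comes from the tame quotient, which has the single relation $\sigma\tau\sigma^{-1}\tau^{-q}$. Evaluation at this relation embeds its $H^2$ with values in $\mu$, which is $H^2(G_q,\mu)\cong\Q_2/\Z_2$, into $\mu$. Hence $\inv_q(\mathrm{tg}\,f)=u_qf(r_q)$ with a unit $u_q$ independent of $f$. The invariants outside $\Sigma\cup S$ vanish. By the reciprocity law, every $f$ therefore annihilates $\sum[r_v]+\sum u_q[r_q]$, and this element lies in
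\[
\sum_\gamma(\gamma-\kappa(\gamma))\cR^{ab}+\sum_q(\tau_q-1)\cR^{ab}.
\]
Replacing $\sigma_q$ by $s\sigma_q$, $s\in\cR$, adds $(1-\tau_q^q)[s]$ to $[r_q]$. As $q$ is odd, $1+\tau_q+\dots+\tau_q^{q-1}$ is invertible on $\cR^{ab}$. So we can remove the second sum, which shows (i).

Let $\cR'$ be the closed normal subgroup generated by the $r_q$ and $H=\cF_0/\cR'$. Write $h^1$ for the dimension of $H^1(-,\F_2)$. By the five-term sequence, $\cR/\cR'$ is normally generated in $H$ by
\[
h^1(H)-h^1(\cG_0)+\dim\ker\big(H^2(\cG_0,\F_2)\to H^2(H,\F_2)\big)
\]
elements. The group $H$ is generated by $\#\Gamma\cdot[L_0:\Q]$ elements and the conjugates of the $\tau_q$, and conjugates which belong to the same prime of $L_0$ agree modulo the Frattini subgroup. Hence $h^1(H)\leq\#S(L_0)+O(1)$. The square roots of $S$-units show $h^1(\cG_0)\geq\#S(L_0)$. Finally, $H^2(\cG_0,\F_2)$ embeds into $H^2_{\mathit{et}}(\cO_{L_0,\Sigma\cup S},\mu_2)$. The maps from the local groups above $S$ to $\cG_0$ lift to $H$, so the classes in the kernel are locally trivial above $S$. By the Kummer sequence, their number is bounded in terms of the class number of $L_0$ and $\#\Sigma(L_0)$.
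\end{proof}

\section{Cocycles in coordinates}\label{coord-sec}

Let $d$ be squarefree. We denote its prime divisors outside $\Sigma$ by $q_1,\dots,q_k$, and assume that $k\geq1$ and that they lie in $S$. We call the $\chi_d(\gamma)$, $\gamma\in\Gamma$, the \emph{signs} of $d$. They determine the $\cL_v$ and $e_d$. Let $T\subset V$ be a stable lattice, $T^*=\Hom(T,\Z_2(1))$ and $W=T\oplus T^*$.

Let $M$ be one of these three lattices. A vector $((c_\gamma),(z_i))\in M^\Gamma\times M^k$ defines an action of $\cF$ on $M$ by affine maps:
\begin{equation}\label{affine}
\gamma\cdot w=\chi_d(\gamma)\gamma w+c_\gamma,\qquad\tau_{q_i}\cdot w=2z_i-w,\qquad\tau_q\cdot w=w\ \text{ for }q\nmid d.
\end{equation}
We call the $z_i$ its \emph{centres}. The linear part of the action is $M_d=M\otimes\chi_d$, and $\Phi(g)=g\cdot0$ is a cocycle $\cF\to M_d$. We put
\[
\delta_i=\sigma_{q_i}\cdot z_i-z_i.
\]
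Then $\Phi(r_{q_i})=2\delta_i$, and $\Phi(r_q)=0$ for $q\nmid d$.

Let $C\subset T^\Gamma$ consist of those $(c_\gamma)$ whose restriction to $\Gamma_v$ extends, for every $v\in\Sigma$, to a cocycle $G_v\to V_d$ with class in $\cL_v$. This is a saturated submodule.

\begin{definition}
A vector $t\in C\times T^k$ has \emph{level $m$} if all $\delta_i$ and all $\Phi(w)$, $w\in R_0$, lie in $2^mT$. We denote by $Z_m=Z_m(d)$ the image of the group of these vectors in $(C\times T^k)/2^m$. In the same way we define $C^*$ and $Z_m^*$, using $T^*$ and the annihilators $\cL_v^\perp$.
\end{definition}

By Proposition~\ref{pres}\,(ii), a vector of level $m$ satisfies $\Phi(\cR)\subset2^mT$.

\begin{lemma}\label{euler}
For $m\geq2$, the quotient $\#Z_m/(2^{me_d}\,\#Z_m^*)$ is bounded above and below by positive constants which are independent of $m$, $d$, $S$ and the choices made at the primes in $S$.
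\end{lemma}

\begin{proof}
Put $\cL_{q_i}=H^1(\Q_{q_i},V_d)=0$. Let $\mathcal S\subset H^1(G_{\Sigma_d},T_d/2^{m-1})$ consist of the classes which, at every $v\in\Sigma_d$, lift to an element of $H^1(\Q_v,T_d)$ with image in $\cL_v$. The analogous group $\mathcal S^*$ is the dual Selmer group (cf.\ \cite{Ru}, \S\S1.3--1.4).

The vectors with $(c_\gamma)\in2C$ form a subgroup of bounded index in $Z_m$. For such a vector, $\Phi/2\bmod2^{m-1}$ is a cocycle with class in $\mathcal S$; on $G_{q_i}$ it lifts to $g\mapsto(z_i-gz_i)/2$. Every cocycle $G_{q_i}\to T_d$ has this shape, so every cocycle with class in $\mathcal S$ is obtained in this way. The kernel of this map is $\prod_i(2^{m-1}T/2^mT)^{\Fr_{q_i}}$, and its order does not change if we replace $T$ by $T^*$. The global invariants of $T_d/2^{m-1}$ and $T_d^*/2^{m-1}$ are killed by $2$. Hence $\#Z_m/\#Z_m^*$ agrees with $\#\mathcal S/\#\mathcal S^*$ up to a bounded factor.

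By the formula of Greenberg and Wiles (\cite{NSW}, 8.7.9), the latter quotient is, again up to a bounded factor, the product over $v\in\Sigma_d$ of the order of the local condition divided by $\#H^0(\Q_v,T_d/2^{m-1})$. At $q_i$ both orders are $\#(T/2)^{\Fr_{q_i}}$. The places in $\Sigma$ contribute $2^{me_d+O(1)}$.
\end{proof}

From now on we regard a pair $t\in C\times T^k$, $t^*\in C^*\times T^{*k}$ as one vector $((c_\gamma),(z_i))$ for $W$. We define
\[
b\big((v,v^*),(w,w^*)\big)=v^*(w),\qquad\beta(x,y)=b(x,y)+b(y,x).
\]
These are equivariant pairings $W\times W\to\Z_2(1)$. We view bilinear forms as linear forms on $W\otimes W$, and write $U^\tp$ for the transpose of a tensor $U$. For a family $U=(U_\gamma)$ of tensors, we put $\partial U=\sum_\gamma(\gamma-\kappa(\gamma))U_\gamma$. Thus $b(\partial U)=0$.

We shall vary the primes and keep the signs and the vector fixed. If $A\subset S$ is a set of primes, each of which has been assigned one of the centres $z_i$, then \eqref{affine} makes sense with $A$ in place of $\{q_1,\dots,q_k\}$. We obtain an $\cF$-module $W_A$ and a cocycle $\Phi_A$. For two such sets $A$, $B$, there is a unique continuous map $\Theta=\Theta_{A,B}:\cF\to W_A\otimes W_B$ with
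\begin{equation}\label{theta}
\Theta(gg')=\Theta(g)+g\Theta(g')+\Phi_A(g)\otimes g\Phi_B(g'),
\end{equation}
which sends $\tau_q$ to $2z\otimes z$ if $q\in A\cap B$ has the centre $z$, and all other generators to $0$. Indeed, $(\Phi_A,\Phi_B,\Theta)$ and the linear parts define a homomorphism from $\cF$ to a semidirect product with a Heisenberg group. This homomorphism kills all $\tau_q^2$. For $A=\{q_1,\dots,q_k\}$, we put
\[
\cT_A=\sum_{i=1}^k2u_{q_i}\,z_i\otimes\delta_i+\sum_{\gamma\in\Gamma}c_\gamma\otimes\gamma\Phi_A(s_\gamma),\qquad P_d(t,t^*)=b(\cT_A).
\]

\begin{lemma}\label{tensor}
Let $d$ and $d'$ have the same signs, and let $A$ and $B$ be their sets of prime divisors outside $\Sigma$. Suppose that $A=B$, or that $A$ and $B$ differ only in their $j$-th primes $p\in A$, $p'\in B$ and $z_j=0$. If $t$ and $t^*$ have level $m$ for both $d$ and $d'$, then
\[
\cT_B-\cT_A^\tp+\Xi_{A,B}+\Omega+\partial\big(\Theta_{A,B}(s_\gamma)\big)_\gamma\equiv0\mod2^{2m}\,W\otimes W.
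\]
Here $\Omega$ depends only on the signs and the $c_\gamma$, and $b(\Omega)=0$. Furthermore, $\Xi_{A,A}=0$, while for $A\neq B$ and $\Theta=\Theta_{A,B}$
\begin{align*}
\Xi_{A,B}&=u_p\Theta(r_p)+u_{p'}\Theta(r_{p'})\\
&=2u_p\big(\Theta(\sigma_p)-\Phi_A(\sigma_p)\otimes\Phi_B(\sigma_p)\big)+2u_{p'}\Theta(\sigma_{p'}).
\end{align*}
\end{lemma}

\begin{proof}
Modulo $2^{2m}$, the restriction of $\Theta$ to $\cR$ is a homomorphism. We apply it to the identity in Proposition~\ref{pres}\,(i). Expanding both sides of $(\gamma s\gamma^{-1})\gamma=\gamma s$ by \eqref{theta}, we find for $s\in\cR$
\[
\Theta(\gamma s\gamma^{-1})=\gamma\Theta(s)+c_\gamma\otimes\gamma\Phi_B(s)-\gamma\Phi_A(s)\otimes c_\gamma.
\]
Next, $r_q\tau_q\sigma_q$ and $\sigma_q\tau_q$ have the same image under $\Theta$. Let $q\in A\cap B$ have the centre $z$, and let $\delta$, $\delta'$ be the values of $\sigma_q\cdot z-z$ for $A$ and $B$. Then
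\begin{align*}
\Theta(\sigma_q\tau_q)&=\Theta(\sigma_q)+2(z+\delta)\otimes\big(z+\delta'-\Phi_B(\sigma_q)\big),\\
\Theta(r_q\tau_q\sigma_q)&=\Theta(r_q)+\Theta(\sigma_q)+2z\otimes\big(z-\Phi_B(\sigma_q)\big)+2\delta\otimes\big(2z-\Phi_B(\sigma_q)\big).
\end{align*}
Hence $\Theta(r_q)=2z\otimes\delta'-2\delta\otimes z+2\delta\otimes\delta'$, and the last term vanishes modulo $2^{2m}$. For $q\in\{p,p'\}$ we have $\Theta(\sigma_q\tau_q)=\Theta(\sigma_q)=-\Theta(\tau_q\sigma_q)$, which gives the second formula for $\Xi_{A,B}$. For $q\notin A\cup B$ we have $\Theta(r_q)=0$.

It remains to consider $\Omega=\sum_{v\in\Sigma}\Theta(r_v)$. The restriction of $b\circ\Theta$ to $\cR_v$ is an equivariant homomorphism to $\Z_2(1)$. Its transgression is, up to sign, the cup-product of a class in $\cL_v^\perp$ with a class in $\cL_v$. This product is zero, since $H^2(G_v,\Z_2(1))$ is torsion-free. Now \eqref{rv} shows $b(\Theta(r_v))=0$.
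\end{proof}

\begin{corollary}\label{pairing}
Modulo $2^{2m}$, $P_d$ induces a bilinear pairing on $Z_m\times Z_m^*$. Let $t$ and $t^*$ have level $m$.
\begin{itemize}
\item[\rm(i)] If one of them has every level, then $P_d(t,t^*)\equiv0\bmod2^{2m}$. In particular, the pairing is not changed by a translation of the origin of $W$.
\item[\rm(ii)] Let $h<m$. If the centres of $t$ are divisible by $2^h$ and its other coordinates by $2^{h+1}$, then $P_d(t,t^*)\equiv0\bmod2^{m+h+1}$.
\end{itemize}
\end{corollary}

\begin{proof}
The expression $b(\cT_A)$ pairs the coordinates of $t^*$ with the quantities $2\delta_i$ and $\Phi(s_\gamma)$ of $t$. In $b(\cT_A^\tp)$ the roles of $t$ and $t^*$ are interchanged. By Lemma~\ref{tensor} for $A=B$, both agree modulo $2^{2m}$. This gives all assertions, because a translation adds the vector of a coboundary, which has every level.
\end{proof}

\section{Variation of the pairing in a cube}\label{cube-sec}

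Let $h\geq2$ and $m=4h$. Let $\Lambda$ be a stable lattice with $2^hW\subset\Lambda\subset W$, and let $2^\nu$ be the largest power of $2$ dividing $\beta$ on $\Lambda$. We assume $\nu<h$ and put
\[
\beta'=2^{-\nu}\beta,\qquad D=5h-\nu>m.
\]
The map $w\mapsto\beta'(w,w)\bmod2$ is linear and $G_\Q$-invariant on $\Lambda$. We lift it to a linear form $\lambda:\Lambda\to\Z_2$, taking $\lambda=0$ if it vanishes; this is the case if $\nu=0$. Write $\lambda^2$ for $\lambda\otimes\lambda$. The form $\beta'-\lambda^2$ is even, so we can choose a bilinear form $a:\Lambda\times\Lambda\to\Z_2$ with
\begin{equation}\label{adef}
a(x,y)+a(y,x)=\beta'(x,y)-\lambda(x)\lambda(y).
\end{equation}
In general, $a$ is not equivariant.

Let $I\subset\{1,\dots,k\}$ have $D$ elements, let $j\in I$ and $I'=I\smallsetminus\{j\}$. We consider the following condition on the vector $(t,t^*)$:
\begin{itemize}
\item[(H)] $z_j=0$, all $c_\gamma$ and $z_i$ lie in $\Lambda$, all $\lambda(c_\gamma)$ are even, and $\lambda(z_i)$ is odd for at most one $i\in I$.
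\end{itemize}
Assuming (H), we put
\[
F(d)=a\big(\Theta_{A',A'}(\sigma_{q_j})\big),\qquad\text{where }A'=\{q_i:i\neq j\}.
\]
A \emph{cube} is a family $(d_x)$, $x\in\{0,1\}^I$, obtained from $d$ by replacing $q_i$, for each $i\in I$, by $p_{i,x_i}$, where $p_{i,0}\neq p_{i,1}$. All primes involved are assumed to be distinct and to lie in $S$. We write $|x|=\sum x_i$.

\begin{proposition}\label{cube}
Suppose that all $d_x$ have the same signs, that $t$ and $t^*$ have level $m$ for all $d_x$, and that {\rm(H)} holds. Then
\[
\sum_x(-1)^{|x|}\,\frac{P_{d_x}(t,t^*)}{2^{5h+1}}\equiv\sum_x(-1)^{|x|}\,\frac{F(d_x)}{2^D}\mod\Z_2.
\]
\end{proposition}

\begin{proof}
We consider pairs of sets $A$, $B$ which both consist of the $q_i$, $i\notin I$, the $p_{i,x_i}$, $i\in I'$, and some subset of $\{p_{j,0},p_{j,1}\}$. Such a pair is described by the variables $x_i\in\{0,1\}$, $i\in I'$, and four \emph{extra variables} in $\{0,1\}$, which record whether $p_{j,0}$ and $p_{j,1}$ belong to $A$ and to $B$. For each variable $x$ put $y=2x$, and let $\cO$ be the $\Z_2$-algebra of functions generated by the $y$'s. As $y^2=2y$, the squarefree monomials form a basis of $\cO$.

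The generator $\tau_{p_{i,1}}$, $i\in I'$, has linear part $1-y_i$, and $\Phi$ and $\Theta$ take the values $y_iz_i$ and $y_i\,z_i\otimes z_i$ on it. For $\tau_{p_{i,0}}$ we have to replace $y_i$ by $2-y_i$. Since $z_j=0$, both $\Phi$ and $\Theta$ vanish on $\tau_{p_{j,0}}$ and $\tau_{p_{j,1}}$. It follows that
\[
\Phi_A(g),\ \Phi_B(g)\in\cO\otimes\Lambda,\qquad\Theta_{A,B}(g)\in\cO\otimes\Lambda\otimes\Lambda\qquad\text{for all }g\in\cF.
\]
We denote the alternating sum over $(x_i)_{i\in I'}$ by a hat. If $f\in\cO$, then $\hat f$ is $\pm2^{D-1}$ times the coefficient of $\prod_{i\in I'}y_i$ in $f$, and this coefficient is a polynomial in the four extra $y$'s.

The map $\Theta_{A,B}+\Theta_{B,A}^\tp-\Phi_A\otimes\Phi_B$ is a cocycle on $\cF$ which vanishes on all $\tau_q$. Neither its values on $\Gamma$ nor the module $W_A\otimes W_B$ depend on $(x_i)_{i\in I'}$. Therefore
\begin{equation}\label{sym}
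\hat\Theta_{A,B}(g)+\hat\Theta_{B,A}(g)^\tp=\big(\Phi_A(g)\otimes\Phi_B(g)\big)^{\wedge}.
\end{equation}

Let an index $e\in\{0,1\}$ stand for the set which contains $p_{j,e}$ but not $p_{j,1-e}$. Lemma~\ref{tensor} gives four congruences, for the pairs $00$, $01$, $10$ and $11$. Subtracting the first from the second and applying $b$, we obtain
\begin{equation}\label{first}
\sum_x(-1)^{|x|}P_{d_x}(t,t^*)\equiv b(\Xi)\mod2^{2m},\qquad\text{where }\Xi=\hat\Xi_{01}.
\end{equation}

Next we show that $\Xi$ is nearly symmetric. Note that $2^{2m}W\otimes W\subset2^{6h}\Lambda\otimes\Lambda$; all further congruences between tensors refer to $\Lambda\otimes\Lambda$. Put
\[
Q_\gamma=(\hat\Theta_{01}+\hat\Theta_{10}-\hat\Theta_{00}-\hat\Theta_{11})(s_\gamma).
\]
This is a difference both in $A$ and in $B$, so it is divisible by $2^{D+1}$. Applying \eqref{sym} to elements of $\cR$, we get $Q_\gamma^\tp\equiv-Q_\gamma$ and $\hat\Xi_{10}\equiv-\Xi^\tp$ modulo $2^{6h}$. The alternating sum of the four congruences therefore reads
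\[
\Xi-\Xi^\tp+\partial Q\equiv0\mod2^{6h}.
\]
Let $U_\gamma$ be the strictly upper triangular part of $Q_\gamma$ in some basis of $\Lambda$. Then $Q_\gamma\equiv U_\gamma-U_\gamma^\tp$ modulo $2^{6h-1}$, and so $\Xi+\partial U$ is symmetric modulo $2^{6h-1}$. The integral form $a_1=2^\nu a+2^{\nu-1}\lambda^2$ differs from $b$ by an alternating form on $\Lambda$. Since $6h-1\geq5h+1$, we conclude that
\[
b(\Xi)=b(\Xi+\partial U)\equiv a_1(\Xi+\partial U)\mod2^{5h+1}.
\]
Now $2^{D+1}$ divides $U$, and $2^{D+2}$ divides $\lambda^2(\partial U)$ because $\lambda$ is invariant modulo $2$. As $\nu+D=5h$, this yields
\begin{equation}\label{second}
b(\Xi)\equiv2^\nu a(\Xi)+2^{\nu-1}\lambda^2(\Xi)\mod2^{5h+1}.
\end{equation}

We compute the two terms. Writing $\sigma_e$, $u_e$ for $\sigma_{p_{j,e}}$, $u_{p_{j,e}}$, we have
\begin{equation}\label{xi}
\Xi/2=u_0\hat\Theta_{01}(\sigma_0)-u_0\big(\Phi_0(\sigma_0)\otimes\Phi_1(\sigma_0)\big)^\wedge+u_1\hat\Theta_{01}(\sigma_1).
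\end{equation}
Note that $\Phi_e(\sigma_e)=\delta_j\in2^mW$. Each of the three terms in \eqref{xi} is divisible by $2^{D-1}$ and, modulo $2^D$, independent of the extra variables. In the middle term we may thus replace $\Phi_1$ by $\Phi_0$, and it vanishes. In the other two we may remove the $j$-th prime from both sets. This shows
\begin{equation}\label{third}
a(\Xi)\equiv2\sum_x(-1)^{|x|}F(d_x)\mod2^{D+1}.
\end{equation}

Finally, we claim that $2^{D+2}$ divides $\lambda^2(\Xi)$. By (H), there is an $i_0\in I'$ such that the reductions of $\lambda\Phi_A$ and $\lambda\Phi_B$ to $\cO/2\cO$ take values in the ideal $(y_{i_0})$, which has square zero. By \eqref{theta}, the reduction of $\lambda^2\Theta_{A,B}$ is then a cocycle. Its values are products of $y_{i_0}$ with polynomials in the extra $y$'s. Hence, in $\lambda^2\Theta_{A,B}(g)$ and in $\lambda\Phi_A(g)\,\lambda\Phi_B(g)$, the coefficient of $\prod_{i\in I'}y_i$ lies in $2\cO$. After applying $\lambda^2$, the three terms of \eqref{xi} are therefore independent of the extra variables even modulo $2^{D+1}$. We replace the pair $01$ by $00$ in the first two terms and by $11$ in the last one. By \eqref{sym}, they then all become divisible by $2^{6h-1}$, which proves the claim. The proposition now follows from \eqref{first}, \eqref{second} and \eqref{third}.
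\end{proof}

\section{The prime divisors of a typical integer}

Let $X$ be large and $\ell=\log\log X$. From now on, $S$ is the set of all primes $q\leq X$ outside $\Sigma$, and $q_1<\dots<q_k$. By an \emph{interval} we mean a set $[y,(1+\ell^{-2})y)$, where $y\leq X$ is an integral power of $1+\ell^{-2}$. A \emph{box} is a subset of $[-X,X]$ of the form
\[
\cX=\{d_0q_1\cdots q_k\mid q_i\in X_i\}\cong X_1\times\dots\times X_k,
\]
where $d_0$ is squarefree with prime divisors in $\Sigma$, and $X_1,\dots,X_k$ are the sets of primes outside $\Sigma$ in distinct intervals, in increasing order.

The boxes are disjoint and contain almost all $d$. Indeed, only $O(X\ell^{-2}\sum_{p\leq X}1/p)=o(X)$ integers have two prime divisors in the same interval. Any other $d$ with $k\leq2\ell$ lies in a box, unless $|d|>X(1+\ell^{-2})^{-2\ell}$.

We use the Chebotarev density theorem in the form of \cite{TZ}, Theorems 1.1 and 1.4. Let $E\neq\Q$ be Galois over $\Q$ with group $H$, degree $n_E$ and absolute discriminant $D_E$, and put $N_E=\log(D_En_E^{n_E})$. If $\log y/N_E$ exceeds an absolute constant, the number of primes up to $y$ with Frobenius in a conjugacy class $\mathcal C$ is
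\[
\frac{\#\mathcal C}{\#H}\big(\mathrm{Li}(y)-\theta(\mathcal C)\,\mathrm{Li}(y^{\beta_1})\big)\Big(1+O\big(e^{-c\log y/N_E}+e^{-c\sqrt{\log y/n_E}}\big)\Big).
\]
Here $c>0$ is absolute, $\beta_1$ is the possible exceptional zero of $\zeta_E$, and $\theta:H\to\{\pm1\}$ is the character to whose $L$-function it belongs; the term is absent if there is no such zero. Consequently, if $\eta>0$ is fixed and $N_E\ll(\log X)^{-\eta}\log y$, then the proportion of primes with Frobenius in $\mathcal C$ in the interval starting at $y$ is
\begin{equation}\label{cheb}
\frac{\#\mathcal C}{\#H}\Big(1-\rho\,\theta(\mathcal C)+O\big(\exp(-(\log X)^{\eta/3})\big)\Big),
\end{equation}
where $\rho\in[0,1]$ does not depend on $\mathcal C$.

\begin{lemma}\label{choice}
Let $\eta>0$ and $n_0$ be fixed. For large $X$, the elements $\Fr_q$ can be chosen with the following property. Let $E|\Q$ be Galois of degree at most $n_0$, and let $f:\Gal(E|\Q)\to\{\pm1\}$ satisfy $f(\zeta g)=-f(g)$ for all $g$ and some $\zeta$ in the commutator subgroup. If $\log D_E\leq(\log X)^{-\eta/2}\log y$, then the mean value of $f(\Fr_q)$ over the primes in the interval starting at $y$ has absolute value at most $\exp(-(\log X)^{\eta/7})$.
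\end{lemma}

\begin{proof}
Conjugate the triples $(G_q,\Fr_q,\tau_q)$ by independent, Haar distributed elements of $G_\Q$. Since $f$ is orthogonal to $1$ and to $\theta$, the expectation of the mean value is $O(\exp(-(\log X)^{\eta/6}))$ by \eqref{cheb}. Its variance is at most $y^{-1/2}$, and $\log y\geq(\log X)^{\eta/2}$. So the bound fails with probability at most $y^{-1/3}$. The number of fields of bounded degree and discriminant at most $D_E$ is $D_E^{O(1)}$ (see \cite{Sch}), hence there are $y^{o(1)}$ pairs $(E,f)$ for each interval. There are $O(\ell^2\log X)$ intervals, so the total probability of a failure tends to zero.
\end{proof}

\begin{proposition}\label{typical}
Let $L|\Q$ be a finite Galois extension, unramified outside $\Sigma$, with group $\Delta$. There is an $\varepsilon\in(0,1/10)$ such that, for every fixed $\eta\in(0,1/10)$, almost all $d$ have the following properties.
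\begin{itemize}
\item[\rm(a)] $|k-\ell|\leq\eta\ell/10$, and $|\log\log q_i-i|\leq\eta\ell/10$ for all $i$.
\item[\rm(b)] Every conjugacy class of $\Delta$ is the Frobenius class of some $q_i$ with $\eta\ell\leq i\leq2\eta\ell$.
\item[\rm(c)] Let $L'|L$ be a quadratic extension which is unramified outside $\Sigma_d$ and ramified above some $q_i$. Then there are more than $\varepsilon\ell$ indices $i$ such that some prime above $q_i$ does not split in $L'|L$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $0\leq s<s'\leq1$. By the Tur\'an--Kubilius inequality, almost all $d$ have $(\omega(s'-s)+o(1))\ell$ prime divisors $q$ with $s\ell<\log\log q\leq s'\ell$ in a given Chebotarev set of density $\omega$. This shows (a) and (b).

Put $n_L=\#\Delta$ and let $L_1$ be the ray class field of $L$ for the modulus $\mathfrak f=8\prod_{v\in\Sigma}v$. By the same argument, there is an $\varepsilon_1>0$ such that, for almost all $d$, at least $2\varepsilon_1\ell$ of the $q_i$ with $i\leq\ell/10$ split completely in $L_1$. We may assume $2^{n_L\varepsilon_1\ell}\leq(\log X)^{0.01}$, and we take $\varepsilon<\varepsilon_1$. We consider only such $d$, and work in a box which contains an element satisfying (a). There the $q_i$ are independent random variables.

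Suppose that $L'$ violates (c). Let $J$ be the set of indices in question and let $j\in J$ be the largest index such that $L'|L$ ramifies above $q_j$. There are at most $\exp(O(\varepsilon\log(1/\varepsilon))\ell)$ pairs $(J,j)$. So it suffices to bound the probability for each pair by $2^{n_L\varepsilon\ell}e^{-c_L\ell}$, with $c_L>0$ independent of $\varepsilon$.

Let $j\leq0.4\,\ell$. We fix the $q_i$, $i\in J$. This leaves $O(2^{n_L\varepsilon\ell})$ possibilities for $L'$. The normal closure $E$ of each has bounded degree, and $N_E\ll(\log X)^{0.42}$. For $i\geq\ell/2$, $i\notin J$, the prime $q_i$ splits completely in $L$ with probability $1/n_L+o(1)$. By \eqref{cheb}, it splits completely in $E$ with probability at most $1/(2n_L)+o(1)$. Hence the probability that all primes above all these $q_i$ split in $L'|L$ is at most $(1-1/(3n_L))^{\ell/3}$.

Let $j>0.4\,\ell$. We fix all primes except $q_j$ and choose $N=\lfloor\varepsilon_1\ell\rfloor$ indices $i\leq\ell/10$, $i\notin J$, such that $q_i$ splits completely in $L_1$. For each of them let $\pi_i\equiv1\bmod\mathfrak f$ generate a prime of $L$ above $q_i$. Let $E$ be obtained from $L$ by adjoining the square roots of all conjugates of the $\pi_i$. Then $\mathcal V=\Gal(E|L)$ is a free $\F_2[\Delta]$-module of rank $N$, and $N_E\ll(\log X)^{0.13}$. The conjugates of the $\pi_i$ are squares above $\Sigma$, and the primes they generate split in $L'|L$. Hilbert reciprocity therefore shows that the Frobenius elements in $\mathcal V$ of the primes outside $\Sigma$ which ramify in $L'|L$ add up to zero.

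The part of this sum which does not come from $q_j$ has at most $2^{n_L\varepsilon\ell}$ possible values. Let $\sigma\in\Gal(E|\Q)$ be a Frobenius element of $q_j$ and let $f$ be the order of its image $\bar\sigma\in\Delta$. The part coming from $q_j$ is $\sum_gg\sigma^fg^{-1}$, where $g$ runs through representatives of a nonempty set of cosets of $\langle\bar\sigma\rangle$. For fixed $\bar\sigma$ and fixed cosets, this is an affine function of $\sigma$. Its linear part is multiplication on $\mathcal V$ by the nonzero element $\sum_gg(1+\bar\sigma+\dots+\bar\sigma^{f-1})$ of $\F_2[\Delta]$, and so has rank at least $N$. By \eqref{cheb}, the probability is $O(2^{n_L\varepsilon\ell-N})$.
\end{proof}

\section{Cancellation}\label{canc-sec}

We fix $T$, $h\geq2$ and $m=4h$. In this section, implied constants may depend on $h$. Let $L$ be the composite of the splitting field of $W/2^{h+1}W$ and all quadratic fields unramified outside $\Sigma$. We take $\varepsilon$ from Proposition~\ref{typical} and put
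\[
\eta=\varepsilon/\big(5\cdot\#(W/2^{h+1}W)\big).
\]
We call $d$ \emph{typical} if it lies in a box and satisfies (a)--(c). We choose the $\Fr_q$ as in Lemma~\ref{choice}, with $n_0$ large in terms of $n$ and $h$, and then apply Proposition~\ref{pres}.

\begin{lemma}\label{cells}
Every box $\cX$ has a partition into $\exp(O(k^m))$ sets, called \emph{cells}, such that the signs, $Z_m(d)$ and $Z_m^*(d)$ are constant on each cell, and the characteristic function of a cell is a product of $\{0,1\}$-valued functions each depending on at most $m$ of the primes $q_i$.
\end{lemma}

\begin{proof}
The affine map by which $\tau_{q_i}$ acts is congruent to the identity modulo $2$. Hence, for fixed signs, the action of an element $g\in\cF$ has an expansion $\sum_J2^{\#J}M_J(g)$, where $J$ runs through the subsets of $\{1,\dots,k\}$ and $M_J(g)$ depends only on $g$, the $c_\gamma$ and the $(q_i,z_i)$, $i\in J$. Modulo $2^m$, only the $J$ with $\#J<m$ contribute. For these $J$, all choices of signs and all $g\in R_0\cup\{\sigma_{q_1},\dots,\sigma_{q_k}\}$, we record $M_J(g)\bmod2^m$ as a function of the $c_\gamma$ and the $z_i$, $i\in J$. We also record the $\chi_{q_i}(\gamma)$. These are $O(k^m)$ data. Each has $O(1)$ possible values and depends on at most $m$ of the primes. Their common level sets have the required properties.
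\end{proof}

Let $Y$ be a cell and let $t$, $t^*$ have level $m$ on $Y$. We denote by $\Lambda(t,t^*)$ the smallest stable lattice in $W$ which contains $2^hW$, all $z_i-z_{i'}$ and all $\gamma\cdot z_i-z_i$. It is the same for all $d\in Y$, and is spanned by $2^hW$ and the $g\cdot z_i-z_{i'}$, $g\in\cF$. We write $\ee(x)=\exp(2\pi\sqrt{-1}\,x)$ for $x\in\Q_2/\Z_2\subset\Q/\Z$.

\begin{proposition}\label{cancel}
Let $Y\subset\cX$ be a cell which contains a typical integer. If $\beta$ is not divisible by $2^h$ on $\Lambda=\Lambda(t,t^*)$, then
\[
\sum_{d\in Y}\ee\big(P_d(t,t^*)/2^{5h+1}\big)\ll\#\cX\cdot\exp\big(-(\log X)^{\eta/8}\big).
\]
\end{proposition}

We use the notation $\beta'$, $\lambda$, $a$, $D$ of section~\ref{cube-sec}. The group $\cF$ acts on $(z_1+\Lambda)/2\Lambda$ through $\cG$. All $\tau_q$ act trivially there, so this action does not depend on the primes. We first choose the directions of the cubes.

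\begin{lemma}\label{indices}
Under the assumptions of Proposition~\ref{cancel} and for large $X$, there are a set $I$ of $D$ indices and a $j\in I$ such that the following hold.
\begin{itemize}
\item[\rm(i)] $\eta\ell\leq i\leq j-\eta\ell$ for all $i\in I'=I\smallsetminus\{j\}$.
\item[\rm(ii)] Condition {\rm(H)} is satisfied after moving the origin to $z_j$.
\item[\rm(iii)] There are distinct $i_1,\dots,i_4\in I'$ and $g,g'\in\cF$ such that $(\beta'-\lambda^2)(v,v')$ is odd for $v=g\cdot z_{i_1}-z_{i_2}$ and $v'=g'\cdot z_{i_3}-z_{i_4}$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a typical $d\in Y$. We call an index $i$ \emph{frequent} if $z_i\equiv z_{i'}\bmod2^{h+1}W$ for more than $5\eta\ell$ indices $i'$. All but at most $\varepsilon\ell$ indices are frequent. Note that $2^{h+1}W\subset2\Lambda$.

Let $\Lambda'\subset\Lambda$ be the stable lattice spanned by $2^hW$ and the $g\cdot z_i-z_{i'}$ with $i$, $i'$ frequent. We claim that $\Lambda'=\Lambda$. Move the origin to a frequent centre. Then $\Phi$ takes values in $\Lambda'$, and we have to show that all $z_i$ lie in $\Lambda'$. Modulo $2\Lambda'$, $\Phi$ is a cocycle of $G_\Q$, and its restriction to $G_L$ is an equivariant homomorphism to $\Lambda'/2\Lambda'$. For frequent $i$, the cocycle is a coboundary on $G_{q_i}$, so this homomorphism vanishes on all decomposition groups above $q_i$. By (c), it is unramified above all $q_i$. Hence $2z_i=\Phi(\tau_{q_i})\in2\Lambda'$ for all $i$, as claimed.

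As $\nu<h$, the form $\beta'$ is even on $2^hW\times\Lambda$. Suppose that $\lambda=0$. Since $\beta'$ is nonzero modulo $2$, the claim gives $v$ and $v'$ as in (iii) with frequent indices. Without changing $v$, $v'$ modulo $2\Lambda$, we can take these indices distinct and in $[\eta\ell,k-\eta\ell]$. We choose the rest of $I'$ in the same range and put $j=k$.

Suppose that $\lambda\neq0$. The map $g\mapsto\lambda(g\cdot z_i-z_i)\bmod2$ is a character of $\cG$ which does not depend on $i$. It is unramified outside $\Sigma$ and vanishes on every $\Fr_{q_i}$, hence is trivial by (b). By the claim, there are then frequent $i$, $i'$ with $\lambda(z_i-z_{i'})$ odd. Using (b), we choose $i_2\in[\eta\ell,2\eta\ell]$ such that $g'=\sigma_{q_{i_2}}$ acts on $L$ as a complex conjugation $\iota$. There is a frequent centre $z$ such that $w=z-z_{i_2}$ has odd $\lambda(w)$. Let $j$ be the largest index with $z_j\equiv z\bmod2^{h+1}W$. We choose the remaining elements of $I$ in $[\eta\ell,j-\eta\ell]$ with centres in the same class. Then (i) and (ii) hold. With $g=1$ we have $v\equiv w$ and, since $g'$ fixes $z_{i_2}$ modulo $2\Lambda$, also $v'\equiv\iota w-w$ modulo $2\Lambda$. Now $\kappa(\iota)=-1$ implies $\beta'(w,\iota w)=0$. So $\beta'(v,v')\equiv\beta'(w,w)$ is odd, while $\lambda(v')$ is even.
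\end{proof}

\begin{proof}[Proof of Proposition~\ref{cancel}]
Take $I$ and $j$ from Lemma~\ref{indices}. By Corollary~\ref{pairing}\,(i), we may assume (H). We fix the primes $q_i$, $i\notin I$, and estimate the mean value over $\prod_{i\in I}X_i$. Using the signs of $Y$, the function $F$ is defined on the whole of this product.

The box norm of a function $f$ on the product is given by letting $\|f\|^{2^D}$ be the mean, over all choices of $p_{i,0},p_{i,1}\in X_i$, of the product of the $2^D$ values $f((p_{i,x_i})_i)$, those with odd $|x|$ being conjugated. It is a norm and bounds the mean value of $f$, see \cite{Gw}. It is not changed if $f$ is multiplied by a $\pm1$-valued function which omits one of the variables. Hence it does not increase if $f$ is multiplied by a $\{0,1\}$-valued function of this kind.

We divide $\prod_{i\in I'}X_i$ into $O(1)$ classes $Y'$ according to the values modulo $2^D$, with respect to $\Lambda$, of the linear part, of $\Phi_{A'}$ and of $\Theta_{A',A'}$ at the elements of $R_0$ and at the $r_{q_i}$, $i\in I'$. Here $A'=\{q_i:i\neq j\}$ as before. By Proposition~\ref{cube}, and by Lemma~\ref{cells} together with $D>m$, we have
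\[
\big\|1_Y1_{Y'}\,\ee(P/2^{5h+1})\big\|=\big\|1_Y1_{Y'}\,\ee(F/2^D)\big\|\leq\big\|1_{Y'}\,\ee(F/2^D)\big\|.
\]
We only need the classes $Y'$ which meet the projection of $Y$. The $2^D$-th power of the right hand side is the mean, over all cubes in the directions $I'$, of
\begin{equation}\label{inner}
\Big|\frac1{\#X_j}\sum_{q\in X_j}\ee\big(a(\hat\Theta_{A',A'}(\sigma_q))/2^D\big)\Big|^2,
\end{equation}
where cubes not contained in $Y'$ count as zero. The cubes with $p_{i,0}=p_{i,1}$ for some $i$ have proportion $O(\exp(-(\log X)^{\eta/2}))$, by (a) and Lemma~\ref{indices}\,(i). We fix one of the other cubes in $Y'$.

Let $\cO'\subset\cO$ be the subalgebra generated by the $y_i$, $i\in I'$, and $R=\cO'/2\cO'=\F_2[y_i]/(y_i^2)$. Reducing the linear part, $\Phi_{A'}$ and $\Theta_{A',A'}$ to $R$, and keeping of the latter only the coefficient $\Theta_{\rm top}$ of $\prod_{i\in I'}y_i$, we obtain a homomorphism $\pi$ from $\cF$ to a finite group of bounded order. The summand in \eqref{inner} is $f(\pi(\sigma_q))$, where $f=(-1)^{a(\Theta_{\rm top})}$.

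We claim that $\pi$ factors through $\cG$. It kills $\tau_q$, and hence $r_q$, unless $q$ is one of the $p_{i,e}$, $i\in I'$. Any function on the cube which is divisible by $2^D$ lies in $2\cO'$. By the definition of $Y'$, the data of an element of $R_0$ are therefore constants in $R$. As $\cR$ acts trivially on $\Lambda/2\Lambda$, this element is killed by $\pi$. The data of $r_{p_{i,e}}$ are trivial where $x_i\neq e$ and constant modulo $2^D$ where $x_i=e$. So its $\Theta_{\rm top}$ vanishes, its linear part is trivial, and its translation part is $y_i\delta_i$. The class of $\delta_i$ modulo $2\Lambda$ is constant on $Y'$ and zero on the projection of $Y$. This proves the claim. Thus $\pi$ cuts out a field $E$ of degree at most $n_0$, unramified outside $\Sigma$ and the $p_{i,e}$, $i\in I'$. By (a) and Lemma~\ref{indices}\,(i), we have $\log D_E\ll(\log X)^{-0.8\eta}\log q$ for $q\in X_j$.

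Write $\tau_i=\tau_{p_{i,1}}$. On $R\otimes\Lambda$, the element $g\tau_ig^{-1}$ acts by $w\mapsto w+y_i(w+g\cdot z_i)$. Hence $[g\tau_{i_1}g^{-1},\tau_{i_2}]$ acts as the translation by $y_{i_1}y_{i_2}(v+\cdots)$, where the dots stand for terms of positive degree. Likewise, $\zeta''=[g'\tau_{i_3}g'^{-1},\tau_{i_4}]$ is the translation by $y_{i_3}y_{i_4}(v'+\cdots)$. Taking the commutator with $\tau_i$ multiplies a translation by $y_i$. Let $\zeta'$ be obtained from the first element by doing so for all remaining $i\in I'$, and put $\zeta=[\zeta',\zeta'']$. Then $\zeta$ acts trivially on $R\otimes\Lambda$, and \eqref{theta} gives
\[
\Theta_{\rm top}(\zeta)=v\otimes v'+v'\otimes v.
\]
By \eqref{adef} and Lemma~\ref{indices}\,(iii), multiplication by $\pi(\zeta)$ changes the sign of $f$. Lemma~\ref{choice} now bounds \eqref{inner} by $\exp(-2(\log X)^{\eta/7})$, and the proposition follows.
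\end{proof}

\section{Proof of Theorem~\ref{main}}

We call a vector $t$ for $T$ \emph{generating} if the $g\cdot z_i-z_{i'}$ span $T$. This depends only on $t$ modulo $2$. We call $d$ \emph{$T$-bad} if $\dim\Sel(V_d)>\max(0,e_d+\alpha(V))$ and there is a generating vector in $C\times T^k$ which has every level.

Suppose that $k\geq1$ and that $d$ violates the assertion of the theorem. Let $\phi$ be a cocycle representing a nonzero Selmer class; it defines an affine action of $\cG$ on $V_d$. As $H^0(\Q_{q_i},V_d)=H^1(\Q_{q_i},V_d)=0$, each $G_{q_i}$ has a unique fixed point $z_i$. The $g\cdot z_i-z_{i'}$ span a bounded stable $\Z_2$-submodule $T$, which is nonzero because $\phi$ is not a coboundary. Since $V$ is irreducible, $T$ is a lattice. Moving the origin to $z_1$, we see that $d$ is $T$-bad. An irreducible representation has only finitely many stable lattices up to homothety. So it suffices to show that, for a fixed $T$, the $T$-bad integers have density zero.

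We fix $h\geq2$ and use the notation of section~\ref{canc-sec}. The constants $C_1,C_2,\dots$ below do not depend on $h$. For $d$ in a cell $Y$, let $N(d)$ be the number of generating $t\in Z_m$ with $P_d(t,Z_m^*)\equiv0\bmod2^{5h+1}$. Then
\begin{equation}\label{count}
N(d)=\frac1{\#Z_m^*}\sum_{\substack{t\in Z_m\\ \text{generating}}}\ \sum_{t^*\in Z_m^*}\ee\big(P_d(t,t^*)/2^{5h+1}\big).
\end{equation}
Note that the elements of $Z_m$ which vanish modulo $2^h$ form a group isomorphic to $Z_{3h}$, and similarly for $Z_m^*$.

Let $d$ be $T$-bad and let $t$ be a generating vector of every level. The vectors of every level form a saturated submodule $Z_\infty\subset C\times T^k$. Its rank is the dimension of the space of Selmer cocycles, that is, $\dim\Sel(V_d)+n\geq e_d+\alpha(V)+n+1$. The elements $t''\in Z_m$ as in Corollary~\ref{pairing}\,(ii) form a group of order at least $2^{-n\#\Gamma}\#Z_{3h}$. By that corollary, all $t+2t'+t''$ with $t'\in Z_\infty$ are counted by $N(d)$. Hence
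\begin{equation}\label{lower}
N(d)\geq C_1^{-1}\,2^{h(e_d+\alpha(V)+n+1)}\,\#Z_{3h}.
\end{equation}

Next we count, for a generating $t$, the $t^*$ such that $2^h$ divides $\beta$ on $\Lambda=\Lambda(t,t^*)$. The lattice $\Lambda$ projects onto $T$, so this condition implies $\Lambda\cap T^*=2^hT^*$. Therefore $\Lambda/2^hW$ is the graph of an equivariant map $\psi:T/2^h\to T^*/2^h$ with $\psi(v)(w)+\psi(w)(v)=0$. These maps are the solutions modulo $2^h$ of a fixed system of linear equations over $\Z_2$, whose solution space over $\Q_2$ has dimension $\alpha(V)$. So there are at most $C_22^{h\alpha(V)}$ of them. Modulo $2^h$, the vector $t^*$ is determined by $t$, $\psi$ and its first centre. Thus there are at most $C_22^{h(\alpha(V)+n)}\#Z^*_{3h}$ such $t^*$. By Lemma~\ref{euler}, their contribution to \eqref{count} is at most
\[
C_2\,2^{h(\alpha(V)+n)}\,\frac{\#Z_{4h}}{\#Z^*_{4h}}\,\#Z^*_{3h}\leq C_3\,2^{h(e_d+\alpha(V)+n)}\,\#Z_{3h}.
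\]

Now suppose that $Y\subset\cX$ contains a typical integer. We sum \eqref{count} over $d\in Y$ and apply Proposition~\ref{cancel} to all other pairs $(t,t^*)$, of which there are $\exp(O_h(\ell))$. Comparing with \eqref{lower}, we see that the number of $T$-bad integers in $Y$ is at most
\[
C_1C_3\,2^{-h}\,\#Y+\#\cX\cdot\exp\big(O_h(\ell)-(\log X)^{\eta/8}\big).
\]
The box $\cX$ has $\exp(O_h(\ell^m))$ cells, and almost all $d$ are typical. Summing over cells and boxes, we find that the $T$-bad integers have upper density at most $C_1C_32^{-h}$. As $h$ is arbitrary, this proves Theorem~\ref{main}.\qed

\section{Proof of Theorem~\ref{appl}}

(i) We may assume that $V$ is irreducible and $\Sigma_d\neq\Sigma$. The local cohomology of $V_d$ vanishes at the primes in $\Sigma_d\smallsetminus\Sigma$. By Poitou--Tate duality (\cite{NSW}, 8.6.7 and 8.6.10), the map in question is surjective, and its kernel is dual to $\Sel(V_d^*)$ for the local conditions $\cL_v=0$. For these, $e_d\leq-\dim H^0(\R,V_d^*)$. By Theorem~\ref{main}, it suffices to show $\alpha(V^*)\leq\dim H^0(\R,V_d^*)$. Suppose that $\alpha(V^*)>0$. Then $V\cong V^*$, and $\alpha(V^*)$ is at most the dimension of the division algebra $\mathrm{End}_{G_\Q}(V^*)$. Moreover, both eigenspaces of complex conjugation are isotropic for a nondegenerate form, hence nonzero. As they are vector spaces over this algebra, the inequality follows.

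\medskip\noindent
(ii) Let $V$ be induced from $H^i_{\mathit{et}}(\bar Y,\Q_2(r))$. By Shapiro's lemma and (i), it suffices to show $H^2(\Q_v,U_d)=0$ for every composition factor $U$ of $V$ and every finite $v$. Otherwise, by local duality, $\Q_2(1-r)$ is a subquotient of $H^i_{\mathit{et}}(\bar Y,\Q_2)$ for an open subgroup of a decomposition group above $v$. For $v\neq2$, the weights of Frobenius on $H^i$ lie in $[0,2i]$, by \cite{dJ} and \cite{RZ}. For $v=2$, the Hodge--Tate decomposition \cite{Fa2} involves only the twists $0,-1,\dots,-i$. In both cases we get $0\leq r-1\leq i$, which was excluded.

\medskip\noindent
(iii) We take $\cL_v=H^1_f(\Q_v,V_d)$. Then $\Sel(V_d)=H^1_f(\Q,V_d)$ and, by \cite{BK}, 3.8.4,
\[
e_d=\dim D_{\mathrm{dR}}(V)/\mathrm{Fil}^0-\dim H^0(\R,V_d).
\]
The upper bound of Theorem~\ref{main} now agrees with the lower bound given by duality.

\medskip\noindent
(iv) By \cite{Fa1}, the rational Tate module $V$ of $A$ is a direct sum of irreducible representations $U$, each of which is cut out by an idempotent of $\mathrm{End}_\Q(A)\otimes\Q_2$, and $\alpha(V)=\mathrm{rank}\,\mathrm{NS}(\bar A)^{G_\Q}$. The two eigenspaces of complex conjugation on $H_1(A(\mathbb C),\Q)$ are isomorphic to $\mathrm{Lie}(A)$ as $\mathrm{End}_\Q(A)$-modules, since this is true after tensoring with $\R$. Furthermore, $D_{\mathrm{dR}}(V)/\mathrm{Fil}^0=\mathrm{Lie}(A)\otimes\Q_2$. So $e_d=0$ for each $U$ and the local conditions $H^1_f$. By \cite{BK}, 3.11, and Theorem~\ref{main}, we obtain for almost all $d$
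\[
\mathrm{corank}\,\Sel_{2^\infty}(A_d)=\sum_U\dim H^1_f(\Q,U_d)\leq\sum_U\alpha(U)\leq\alpha(V).
\]
If $\mathrm{End}_\Q(A)=\Z$, then $\alpha(V)=1$.\qed

\begin{thebibliography}{NSW}
\bibitem[BS]{BS} M.~Bhargava, A.~Shankar, \emph{The average number of elements in the $4$-Selmer groups of elliptic curves is $7$}. arXiv:1312.7333.
\bibitem[BK]{BK} S.~Bloch, K.~Kato, \emph{$L$-functions and Tamagawa numbers of motives}. The Grothendieck Festschrift I, Birkh\"auser 1990, 333--400.
\bibitem[dJ]{dJ} A.~J.~de Jong, \emph{Smoothness, semi-stability and alterations}. Publ.\ Math.\ IH\'ES 83 (1996), 51--93.
\bibitem[EL]{EL} J.~Ellenberg, A.~Landesman, \emph{Homological stability for generalized Hurwitz spaces and Selmer groups in quadratic twist families over function fields}. arXiv:2310.16286.
\bibitem[Fa1]{Fa1} G.~Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}. Invent.\ Math.\ 73 (1983), 349--366.
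\bibitem[Fa2]{Fa2} G.~Faltings, \emph{$p$-adic Hodge theory}. J.\ Amer.\ Math.\ Soc.\ 1 (1988), 255--299.
\bibitem[Fl]{Fl} M.~Flach, \emph{A generalisation of the Cassels--Tate pairing}. J.\ reine angew.\ Math.\ 412 (1990), 113--127.
\bibitem[Go]{Go} D.~Goldfeld, \emph{Conjectures on elliptic curves over quadratic fields}. Lecture Notes in Math.\ 751, Springer 1979, 108--118.
\bibitem[Gw]{Gw} W.~T.~Gowers, \emph{Hypergraph regularity and the multidimensional Szemer\'edi theorem}. Ann.\ of Math.\ 166 (2007), 897--946.
\bibitem[Ja]{Ja} U.~Jannsen, \emph{On the $\ell$-adic cohomology of varieties over number fields and its Galois cohomology}. Galois groups over $\Q$, MSRI Publ.\ 16, Springer 1989, 315--360.
\bibitem[Ko]{Ko} H.~Koch, \emph{Galois theory of $p$-extensions}. Springer 2002.
\bibitem[KP]{KP} P.~Koymans, C.~Pagano, \emph{On Stevenhagen's conjecture}. arXiv:2201.13424.
\bibitem[KS]{KS} P.~Koymans, A.~Smith, \emph{Tamagawa ratios and unbounded Selmer moments}. arXiv:2606.31649.
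\bibitem[MS]{MS} A.~Morgan, A.~Smith, \emph{The Cassels--Tate pairing for finite Galois modules}. arXiv:2103.08530.
\bibitem[NSW]{NSW} J.~Neukirch, A.~Schmidt, K.~Wingberg, \emph{Cohomology of number fields}, 2nd ed. Springer 2008.
\bibitem[RZ]{RZ} M.~Rapoport, Th.~Zink, \emph{\"Uber die lokale Zetafunktion von Shimuravariet\"aten}. Invent.\ Math.\ 68 (1982), 21--101.
\bibitem[Ru]{Ru} K.~Rubin, \emph{Euler systems}. Ann.\ of Math.\ Studies 147, Princeton 2000.
\bibitem[Sch]{Sch} W.~M.~Schmidt, \emph{Number fields of given degree and bounded discriminant}. Ast\'erisque 228 (1995), 189--195.
\bibitem[Sm1]{Sm1} A.~Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I}. arXiv:2207.05674.
\bibitem[Sm2]{Sm2} A.~Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families II}. arXiv:2207.05143.
\bibitem[Sm3]{Sm3} A.~Smith, \emph{The Birch and Swinnerton-Dyer conjecture implies Goldfeld's conjecture}. arXiv:2503.17619.
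\bibitem[So]{So} C.~Soul\'e, \emph{$K$-th\'eorie des anneaux d'entiers de corps de nombres et cohomologie \'etale}. Invent.\ Math.\ 55 (1979), 251--295.
\bibitem[TZ]{TZ} J.~Thorner, A.~Zaman, \emph{A unified and improved Chebotarev density theorem}. Algebra Number Theory 13 (2019), 1039--1068.
\end{thebibliography}

\end{document}
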